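\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\ph}{\varphi}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\pf}{{\noindent \bf Proof. }}
\newcommand{\eproof}{{\mbox{\ }~\hfill\mbox{\large $\Box$}\par\vskip 10pt}}

\numberwithin{equation}{section}
\begin{document}

\title[Complex spherical waves in hyperbolic space]{Complex spherical waves and inverse scattering at one energy in hyperbolic space}
\author{Claude}
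\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem of finding a potential in hyperbolic space from its scattering matrix at one energy. In Euclidean space there are nonzero short range potentials which do not scatter at all at a given energy. We prove that in hyperbolic space of any dimension $n\ge2$ every short range potential is determined. No smoothness, smallness or exponential decay is assumed. The proof uses \emph{complex spherical waves} centered on the sphere at infinity. Their singularities have finite order, and so they can be produced by localized incoming data.

Incoming data on an open set $\Gamma_+$ and observations on an open set $\Gamma_-$ suffice as soon as the convex hulls of $\Gamma_+$ and $\Gamma_-$ meet. The two sets may be arbitrarily small and disjoint. Uniqueness fails whenever the closed convex hulls are disjoint. The same two statements hold for the Calder\'on problem with bounded potentials in a Euclidean ball.
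\end{abstract}

\maketitle

\section{Introduction}

Inverse scattering at a fixed energy is usually studied with the exponentially growing solutions of Faddeev \cite{fa} and of Sylvester and Uhlmann \cite{su}. Their growth has to be paid for by the decay of the potential. In $\R^3$, Novikov \cite{no} proved uniqueness for exponentially decreasing potentials; see also \cite{uv}. For short range potentials uniqueness is false. There are transparent potentials of order $|x|^{-3/2}$ in $\R^3$ \cite{sab}, and transparent Schwartz potentials in $\R^2$ \cite{gn}.

Less is known in hyperbolic geometry. The scattering matrices at \emph{all} energies determine an asymptotically hyperbolic manifold \cite{sb}, \cite{ik}. At one energy, Joshi and S\'a Barreto \cite{js} recovered the Taylor series at infinity of coefficients which are smooth up to the boundary. Global results at one energy exist for Einstein metrics \cite{gs} and under separation of variables \cite{dkn1}. Isozaki \cite{iso} constructed solutions of Faddeev type in hyperbolic space and recovered compactly supported potentials for $n\ge3$. To our knowledge, uniqueness has remained open for short range potentials. One obstacle is that, in the half-space model, solutions of Faddeev type grow exponentially along the boundary hyperplane and are not admissible as scattering data.

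Salo and Wang \cite{sw} met this obstacle when they studied cavities in an infinite slab. They replaced the exponentials by complex spherical waves, whose size is a large power of the distance to a point. They obtained these waves on an unbounded domain from a Carleman estimate with the logarithmic weight of \cite{ksu} and half-integer exponents, and they showed that the boundary data of the waves can be localized.

In this paper we carry that idea to hyperbolic space, with the center of the waves placed at infinity. We show that the scattering matrix at any one energy inside the continuous spectrum determines a real potential satisfying $|V|\le C(1+d)^{-1-\eps}$, where $d$ is the hyperbolic distance to the origin. It is enough to send waves from an open set $\Gamma_+$ of the sphere at infinity and to observe them on an open set $\Gamma_-$, provided that no hyperplane separates $\Gamma_+$ from $\Gamma_-$. For example, $\Gamma_+=\Gamma_-$ can be any nonempty open set. If a hyperplane strictly separates the closures, uniqueness fails. This is Theorem~\ref{main}.

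The method also applies to the Calder\'on problem with data on disjoint sets, a question raised in \cite{ks}. For coinciding sets in a ball of dimension $n\ge3$, uniqueness is due to Isakov \cite{isa}, and the preprint \cite{oa} treats smooth metrics on compact manifolds with input and observation on the same patch. For disjoint sets, Imanuvilov, Uhlmann and Yamamoto \cite{iuy} proved uniqueness for regular potentials in the plane when the arcs interlace. Daud\'e, Kamran and Nicoleau \cite{dkn2} found counterexamples on cylinders by means of one-dimensional isospectral potentials, and our counterexamples rest on the same mechanism. Theorem~\ref{ball} gives the convex hull criterion for bounded potentials in a ball of any dimension.

For slowly decaying potentials the usual limit in the integral identity diverges at infinity, so we argue differently. We expand the Green function of the first potential in complex spherical waves, and replace each wave by the wave for the second potential having the same data. This produces a kernel which solves one equation in each variable. Kernels belonging to different centers fit together, and the singularity on the diagonal shows that the potentials agree. Such kernels go back to the transformation operators of Gelfand and Levitan and their multidimensional version in \cite{fa}. As we recall it, continuation of a mixed Green kernel is also a theme of \cite{oa}; we use no result from there. The duality argument in Proposition~\ref{dense} follows \cite{uv}.

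The Carleman estimate is proved in Section~2, and complex spherical waves are constructed and localized in Section~3. Section~4 solves the inverse scattering problem. The Euclidean ball is treated in Section~5.

\section{Carleman estimate with a radiation condition}\label{sec2}

Let $\B$ be the unit ball of $\R^n$, $n\ge2$, with the metric of curvature $-1$, and let $d(X)$ be the distance from $X$ to the origin. We write $\lb u,v\rb=\int uv$ and use ${}^T$ for transposes in this bilinear pairing. Fix $k>0$ and put
$$
s=\frac{n-1}2-ik,\qquad P_0=-\Delta-\frac{(n-1)^2}4-k^2,\qquad P_V=P_0+V.
$$
A potential $V$ is \emph{short range} if it is real, measurable, and
\begin{equation}\label{short}
|V|\le C(1+d)^{-1-\eps}\quad\text{for some }\eps>0.
\end{equation}
We fix $\sigma$ with $1<2\sigma<1+\eps$. The explicit resolvent kernel (see \cite{ik}) shows that, for $F\in C_c^\infty(\B)$, the function $(1-|X|^2)^{-s}(P_0-i0)^{-1}F$ is smooth on $\overline\B$. Its value at $q\in\partial\B$ is a nonzero constant times
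\begin{equation}\label{far}
\int\Big(\frac{1-|X|^2}{|X-q|^2}\Big)^sF(X)\,dX.
\end{equation}

Choose two distinct points $p_-,p_+\in\partial\B$. A M\"obius map takes $\B$ to the half-space $\{(x,y):y>0\}$, with $p_-\mapsto0$ and $p_+\mapsto\infty$. Write
$$
(x,y)=e^t\Big(\omega\tanh r,\frac1{\cosh r}\Big),\qquad\omega\in\Sp^{n-2}.
$$
After a dilation, $t=\log(|X-p_-|/|X-p_+|)$. The sets $\{t<c\}$ and $\{t>c\}$ are hyperbolic half-spaces, and $r+|t|\le C(1+d)$. The metric is $dr^2+\cosh^2r\,dt^2+\sinh^2r\,d\omega^2$, with density $J=\cosh r\sinh^{n-2}r$. The variables $(t,\omega)$ parametrize $\partial\B\setminus\{p_\pm\}$.

Let $Z_l$ be a spherical harmonic of degree $l$ on $\Sp^{n-2}$. For $n=2$ this means an even ($l=0$) or odd ($l=1$) function. On $J^{-1/2}e^{\lambda t}Z_l(\omega)v(r)$ the operator $P_0$ acts as
\begin{equation}\label{ode}
-v''+\Big(\frac{\alpha^2-\frac14}{\sinh^2r}-\frac{\mu}{\cosh^2r}-k^2\Big)v,\qquad \alpha=l+\frac{n-3}2,\quad\mu=\lambda^2-\frac14 .
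\end{equation}
Let $f$ be the null solution with $f\sim e^{ikr}$ at infinity. The null solution which is regular on the axis $r=0$ is
$$
g=\sinh^{\alpha+\frac12}r\,\cosh^{\lambda+\frac12}r\ {}_2F_1\big(\tfrac{1+\alpha+\lambda-ik}2,\tfrac{1+\alpha+\lambda+ik}2;1+\alpha;-\sinh^2r\big).
$$
Both are entire in $\mu$. At infinity $g=c_+e^{ikr}+c_-e^{-ikr}+o(1)$, where
\begin{equation}\label{cpm}
c_\pm=\frac{2^{\mp ik}\,\Gamma(1+\alpha)\Gamma(\pm ik)}{\Gamma\big(\frac{1+\alpha+\lambda\pm ik}2\big)\Gamma\big(\frac{1+\alpha-\lambda\pm ik}2\big)}.
\end{equation}
The outgoing Green function of \eqref{ode} is
$$
N(r,r')=\frac{i}{2kc_-}\,g(\min(r,r'))\,f(\max(r,r')).
$$
Its poles in $\lambda$ are simple. They are the points $\pm\lambda_m$, where $\lambda_m=s+m$ and $m=l,l+2,\dots$. Put $\varpi(r)=\coth^{1/6}r$.

\begin{lma}\label{green}
There is a constant $C$, depending only on $k$, with the following properties. If $|\lambda\pm\lambda_m|\ge1/4$ for all $m\ge0$, then
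\begin{gather}
|N(r,r')|\le C\varpi(r)\varpi(r'),\label{n1}\\
\int_0^\infty\frac{|N(r,r')|^2}{\cosh^2r}\,dr\le\frac{C\varpi(r')^2}{|\re\lambda|}\quad\text{when }|\re\lambda|\ge1.\label{n2}
\end{gather}
If $c_-=0$, then $|f|\le C\varpi$.
\end{lma}

\pf We begin with \eqref{n1} for all real $\mu$. We claim that there is $r_1\ge0$ such that
\begin{equation}\label{claim}
\begin{gathered}|f|\le C\varpi\quad\text{on }(r_1,\infty),\\
0<g(r)\le Ce^{-(r'-r)/2}g(r')\quad\text{for }0<r\le r'\le r_1.
\end{gathered}
\end{equation}
Assume this for the moment. Since $g$ is real, $|g|\le2|c_-||f|$, and \eqref{n1} follows for $r,r'\ge r_1$. For $r\le r_1\le r'$ we use $N(r,r')=N(r_1,r')g(r)/g(r_1)$. For $r\le r'\le r_1$ we use
$$
N(r,r')=g(r)g(r')\Big(\frac{N(r_1,r_1)}{g(r_1)^2}+\int_{r'}^{r_1}g^{-2}\Big).
$$

To prove \eqref{claim}, first let $n=2$, so that the potential in \eqref{ode} is $U=-\mu/\cosh^2r$. If $\mu\ge0$, then $|f|^2+|f'|^2/(k^2-U)$ increases to $2$, and we take $r_1=0$. If $\mu<0$, let $r_1$ be the least $r\ge0$ with $U(r)\le k^2+1$. Then $\int_{r_1}^\infty U\le C$, so the Volterra equation bounds $f$ on $(r_1,\infty)$. On $(0,r_1)$ we have $g''\ge g>0$, so $g/\cosh r$ is nondecreasing.

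Now let $n\ge3$, so that $\alpha\ge0$. Define $\zeta$ by $\sinh\zeta\sinh r=1$. Then $v=f\sinh^{1/2}\zeta$ and $g\sinh^{1/2}\zeta$ solve
$$
v_{\zeta\zeta}+Qv=0,\qquad Q=\frac{\mu}{\cosh^2\zeta}+\frac{k^2+\frac14}{\sinh^2\zeta}-\alpha^2.
$$
The set $\{Q>0\}$ is an interval $(0,\zeta_1)$, $\zeta_1\le\infty$, on which $Q$ decreases. For $\mu<0$ this is seen from $Q\sinh^2\zeta$. Let $r_1$ correspond to $\zeta_1$. The function $g\sinh^{1/2}\zeta$ is positive and bounded near $\zeta=\infty$. By convexity it is positive and nonincreasing on $[\zeta_1,\infty)$. This proves the second part of \eqref{claim}.

The first part says that
\begin{equation}\label{vbound}
|v|^2\le C\sinh\zeta\,\cosh^{1/3}\zeta\quad\text{on }(0,\zeta_1).
\end{equation}
Let $\kappa=\max(1,\mu-\alpha^2)^{1/2}$ and $\zeta_0=\min(1/\kappa,\zeta_1)$. Since $Q(\zeta_0)\ge0$ and $\zeta_0\le1/\kappa$, we have $|Q-(k^2+\frac14)\zeta^{-2}|\le C\zeta_0^{-2}$ on $(0,\zeta_0]$. The Volterra equation based on $\zeta^{1/2\pm ik}$ gives $|v|+\zeta|v_\zeta|\le C\zeta^{1/2}$ there. If $\zeta_0<\zeta_1$, the energy $|v_\zeta|^2+Q|v|^2$ is at most $C\kappa$ at $\zeta_0=1/\kappa$, and its derivative is $Q_\zeta|v|^2$. Hence, on $[\zeta_0,\zeta_1)$,
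\begin{equation}\label{energy}
|v_\zeta|^2+Q|v|^2+\int_{\zeta_0}^{\zeta}|Q_\zeta||v|^2\le C\kappa .
\end{equation}
In particular $M:=|v(\zeta)|\le C\kappa^{1/2}\zeta$. This gives \eqref{vbound} if $\kappa=1$ or $\zeta\le2/\kappa$. In the remaining case $Q\ge\kappa^2-\mu\tanh^2\zeta$. If $\mu\tanh^2\zeta\le\kappa^2/2$, then $M^2\le C/\kappa\le C\zeta$. Otherwise $|Q_\zeta|\ge\kappa^2/(2\sinh\zeta\cosh\zeta)$ throughout $[\zeta/2,\zeta]$, and $|v|\ge M/2$ on a subinterval of length $cM\kappa^{-1/2}$. Then \eqref{energy} gives $M^3\le C\kappa^{-1/2}\sinh\zeta\cosh\zeta$. Since $1/\kappa\le C\tanh\zeta$, this proves \eqref{vbound}.

Next let $\im\mu\ge0$. Here $N$ has no poles. For real numbers $a_1,a_2$ and points $\rho_1,\rho_2>0$, put $u=\sum a_iN(\cdot,\rho_i)$ and $\Phi=\sum a_iu(\rho_i)$. Integration by parts gives
\begin{equation}\label{flux}
\im\Phi=k\lim_{r\to\infty}|u|^2+\im\mu\int_0^\infty\frac{|u|^2}{\cosh^2r}\,dr .
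\end{equation}
Thus $\Phi+i$, as a function of $\mu$, has positive imaginary part and is therefore an outer function. Its modulus is at most its supremum on the real line. By polarization, \eqref{n1} holds for $\im\mu\ge0$. By \eqref{flux}, the integral in \eqref{n2} is at most $C\varpi(r')^2/|\im\mu|$.

For $\im\mu\le0$, complex conjugation gives the same two bounds for the incoming Green function $N^-$. Letting $r'\to\infty$ we obtain
$$
|g/c_+|\le C\varpi,\qquad\int|g/c_+|^2\cosh^{-2}r\,dr\le C/|\im\mu| .
$$
This proves the last assertion, because $f=g/c_+$ when $c_-=0$. We also have
$$
N(r,r')=N^-(r,r')+\frac i{2k}\,\frac{c_+}{c_-}\,\frac{g(r)}{c_+}\,\frac{g(r')}{c_+}.
$$
By Stirling's formula and the reflection formula, $\Gamma(z)/\Gamma(z+ik)$ is bounded when $z$ stays at a fixed distance from the poles of $\Gamma$. So \eqref{cpm} bounds $c_+/c_-$ when $|\lambda\pm\lambda_m|\ge1/8$ for all $m$. Both bounds therefore hold for $N$ in that region.

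Finally, $\|N(\cdot,r')/\cosh\|_{L^2}$ is subharmonic in $\lambda$, and we have bounded it by $C\varpi(r')|\re\lambda\,\im\lambda|^{-1/2}$. Averaging over a disc of radius $1/8$ gives \eqref{n2}.\eproof

Let $H_\pm=(1+r)^{\mp\sigma}L^2(\B)$, with norms $\|\cdot\|_\pm$. Multiplication by $V$ maps $H_-$ to $H_+$, and the part of $V$ outside a large compact set has small norm. Let $\D_\tau$ be the space of $u\in e^{\tau t}H_-$ such that $P_0u\in e^{\tau t}H_+$ and the limit
$$
bu=\lim_{r\to\infty}e^{-ikr}J^{1/2}u
$$
exists in $e^{\tau t}L^2(dt\,d\omega)$. The last requirement is the radiation condition.

Caccioppoli's inequality gives $\nabla u\in e^{\tau t}H_-$ for $u\in\D_\tau$. Any $\chi\in C^\infty(\overline\B)$ satisfies $|\nabla\chi|+|\Delta\chi|\le Ce^{-d}$. Hence $\chi u\in\D_\tau$ and $b(\chi u)=\chi\,bu$. We write $\chi_\pm$ for any smooth function of $t$ which is $1$ near $\pm\infty$ and $0$ near $\mp\infty$. For $\tau<\tau'$, the space $\D_\tau+\D_{\tau'}$ consists of the $u$ with $\chi_-u\in\D_\tau$ and $\chi_+u\in\D_{\tau'}$.

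As in \cite{sw}, we choose the exponents halfway between the exceptional ones:
$$
\tau_m=\re\lambda_m-\tfrac12,\qquad S=\{0\}\cup\{\pm\tau_m:m\ge0\}.
$$
Let $\Y_m$ be the span of the functions $J^{-1/2}f(r)Z_l(\omega)$ with $\lambda=\lambda_m$ and $l=m,m-2,\dots$. It has finite dimension. By Lemma~\ref{green},
\begin{equation}\label{obs}
\int|Y|^2(1+r)^{-2\sigma}J\,dr\,d\omega\le C\|bY\|^2_{L^2(\Sp^{n-2})},\qquad Y\in\Y_m,
\end{equation}
with $C$ independent of $m$.

\begin{prp}\label{carleman}
For $\tau\in S$ the map $P_0:\D_\tau\to e^{\tau t}H_+$ is bijective. Its inverse $R_\tau$ satisfies $R_\tau^T=R_{-\tau}$. For $u\in\D_\tau$,
\begin{equation}\label{care}
\|e^{-\tau t}u\|_-+\|e^{-\tau t}bu\|_{L^2}\le\eta(\tau)\|e^{-\tau t}P_0u\|_+,
\end{equation}
where $\eta$ is bounded and $\eta(\tau)\to0$ as $|\tau|\to\infty$. If $|\tau|\ge1$, then also
\begin{equation}\label{gain}
\|e^{-\tau t}u\|_-\le C|\tau|^{-1/2}\|e^{-\tau t}\cosh r\,P_0u\|_{L^2}.
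\end{equation}
For $0\le\tau<\tau'$ in $S$, the kernel of $P_0$ in $\D_\tau+\D_{\tau'}$ is the sum of the spaces $e^{\lambda_mt}\Y_m$ with $\tau<\re\lambda_m<\tau'$.
\end{prp}

\pf Take the Fourier transform of $J^{1/2}e^{-\tau t}F$ in $t$, expand in spherical harmonics, and apply $N$ with $\lambda=\tau+i\xi$. This defines $R_\tau F$. The weighted Hilbert--Schmidt norms of $N$ are uniformly bounded by \eqref{n1}. Plancherel's theorem and dominated convergence show that $R_\tau F\in\D_\tau$. The operator $bR_\tau$ has the kernel $\lim_{r\to\infty}e^{-ikr}N(r,r')$, which inherits \eqref{n1} and \eqref{n2}.

For large $|\tau|$, use \eqref{n2} where $r<\frac14\log|\tau|$ and \eqref{n1} elsewhere. This gives \eqref{care} with $\eta=C|\tau|^{-1/4}+C(\log|\tau|)^{1/2-\sigma}$. Estimate \eqref{gain} follows from \eqref{n2}. Since $N$ is symmetric and even in $\lambda$, we have $R_\tau^T=R_{-\tau}$.

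The components of a null solution in $\D_\tau$ are multiples of $g$. They vanish by the radiation condition, since $c_-\ne0$. A null solution in $\D_\tau+\D_{\tau'}$ therefore has the form $(R_\tau-R_{\tau'})F$ with $F\in e^{\tau t}H_+\cap e^{\tau't}H_+$. The last assertion follows by moving the line of integration, first for a dense set of $F$.\eproof

We norm $\D_\tau$ by $\|e^{-\tau t}P_0u\|_+$. For large $|\tau|$, $\tau\in S$, a Neumann series shows that $P_V:\D_\tau\to e^{\tau t}H_+$ has the inverse
$$
G^V_\tau=(1+R_\tau V)^{-1}R_\tau .
$$
Estimates \eqref{care} and \eqref{gain} hold for $P_V$ up to a constant factor, and $(G_\tau^V)^T=G^V_{-\tau}$. The next lemma has a mirror image at $p_+$, obtained from $t\mapsto-t$.

\begin{lma}\label{decay}
Let $w\in\D_0$ and suppose that $bw=0$ for $t<c$.

\noindent{\rm(i).} If $0<\tau\in S$ and $1_{\{t<c\}}P_Vw\in e^{\tau t}H_+$, then $\chi_-w\in\D_\tau$.

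\noindent{\rm(ii).} If $P_Vw=0$ for $t<c$, then $w=0$ for $t<c$.
\end{lma}

\pf (i). Let $R(\lambda)$ be the operator in $(r,\omega)$ defined by $N$. By \eqref{obs} there are bounded maps $E_m:L^2(\Sp^{n-2})\to\Y_m$ with $E_mbY=Y$ on $\Y_m$. For the finitely many $m$ with $\re\lambda_m<\tau$, choose polynomial multiples $e_m(\lambda)$ of $e^{\lambda^2}$ such that $e_m(\lambda_{m'})=\delta_{mm'}$. All residues cancel in
$$
R(\lambda)-\sum_me_m(\lambda)E_m\,bR(\lambda),
$$
so this family is holomorphic and bounded for $0\le\re\lambda\le\tau$. It defines bounded operators $H_+\to H_-$ and $e^{\tau t}H_+\to e^{\tau t}H_-$ which agree on the intersection. We call both $\tilde R$. If $u\in\D_0$ and $bu=0$, then $u=\tilde RP_0u$.

Let $u=\chi_-w$, with $\chi_-$ supported in $\{t<-L\}$, and let $V_L=1_{\{t<-L\}}V$. For large $L$ we have $bu=0$, and so
$$
u=\tilde RP_Vu-\tilde RV_Lu,\qquad P_Vu\in H_+\cap e^{\tau t}H_+ .
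$$
For large $L$ the operator $\tilde RV_L$ is a contraction on both $H_-$ and $e^{\tau t}H_-$. Hence $u\in e^{\tau t}H_-$ and $P_0u\in e^{\tau t}H_+$. The function $u-R_\tau P_0u$ is a finite sum of terms $e^{\lambda_mt}Y_m$ and lies in $e^{\tau t}H_-$, so it is zero.

\medskip\noindent(ii). Let $c'<c$, and let $\chi_-$ be $1$ for $t\le c'$ and supported in $\{t<c\}$. By (i) we may apply \eqref{care} for $P_V$ to $\chi_-w$ for all large $\tau\in S$. This gives $\|e^{-\tau(t-c')}\chi_-w\|_-\le C$. Letting $\tau\to\infty$, we find $w=0$ for $t<c'$.\eproof

The map $P_V:\D_0\to H_+$ is also invertible. Indeed, $V$ is a compact perturbation. For $\tau=0$ the parameter $\mu$ is real, and the computation in \eqref{flux} gives $\im\int\bar wP_0w=-k\|bw\|^2$. So $P_Vw=0$ implies $bw=0$, and then $w=0$ by Lemma~\ref{decay}. We denote the inverse by $G_0^V$.

We shall have to compare different pairs $p_\pm$. Let $L_+=(1+d)^{-\sigma}L^2(\B)$ and
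$$
\D=R_0L_+=\{u\in\D_0:P_0u\in L_+\}.
$$
On $C_c^\infty$ we have $R_0=(P_0-i0)^{-1}$, because the latter maps $C_c^\infty$ into $\D_0$. Hence $\D$ does not depend on $p_\pm$. For $u\in\D$, the function $bu$ is a smooth nonvanishing multiple of \eqref{far} with $F=P_0u$. Since $VH_-\subset L_+$, the operator $G_0^V$ restricts to a bijection $G^V:L_+\to\D$ which is independent of $p_\pm$. This is the outgoing resolvent.

For $p\in\partial\B$ we write $u\sim_pu'$ if there is $\chi\in C^\infty(\overline\B)$, equal to $1$ near $p$, such that $\chi(u-u')\in\D$ and $b(\chi(u-u'))=0$. This is an equivalence relation and does not depend on $p_\pm$. Lemma~\ref{decay} and interior unique continuation for bounded potentials give the following principle.

\medskip\noindent(UC) \emph{Let $u,u'$ solve $P_Vu=0$ in a connected open subset of $\B$ which contains all points of $\B$ near $p$. If $u\sim_pu'$, then $u=u'$.}

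\section{Complex spherical waves in hyperbolic space}\label{sec3}

For $0\le\tau<\tau'$ in $S$, our complex spherical waves are the elements of
$$
\E^V(\tau,\tau')=\{u\in\D_\tau+\D_{\tau'}:P_Vu=0\}.
$$
For $V=0$ and $n\ge3$, a typical one is $y^s(x_1+ix_2)^m$. Any $u\in\D_\tau+\D_{\tau'}$ can be written as
\begin{equation}\label{split}
u=R_\tau(1_{\{t<0\}}P_0u)+R_{\tau'}(1_{\{t>0\}}P_0u)+z,\qquad z\in\E^0(\tau,\tau').
\end{equation}
For $P_0u=-Vu$ this is a Fredholm equation, so $\E^V(\tau,\tau')$ has finite dimension.

We now describe the scattering data. For $h\in L^2(\partial\B)$ put
$$
\Pi^0h(X)=\int_{\partial\B}\Big(\frac{1-|X|^2}{|X-q|^2}\Big)^sh(q)\,dq,\qquad\Pi^Vh=\Pi^0h-G^V(V\Pi^0h).
$$
The operator $\Pi^0$ is the transpose of \eqref{far}. It is bounded into $(1+d)^\sigma L^2$, by \eqref{care} for two disjoint pairs $p_\pm$. The \emph{scattering amplitude} is the bounded operator $A_V$ on $L^2(\partial\B)$ defined by
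\begin{equation}\label{amp}
\lb A_Vh,h'\rb=\int V\,\Pi^Vh\,\Pi^0h'\,dX.
\end{equation}
Since $\Pi^Vh-\Pi^0h=-R_0V\Pi^Vh$, the function $A_Vh$ is a nonvanishing multiple of $b(\Pi^Vh-\Pi^0h)$. Thus, up to normalization, $A_V$ is the difference between the scattering matrices of $V$ and of $0$ at the energy $(n-1)^2/4+k^2$.

For $h\in C_c^\infty(\R\times\Sp^{n-2})$, and $\tau=0$ or $\tau\in S$ large, define $\Pi^V_\tau h$ by
$$
\lb F,\Pi^V_\tau h\rb=\lb bG^V_{-\tau}F,h\rb .
$$
By \eqref{far} and the identity $G_0^V=R_0(1-VG_0^V)$, we have $\Pi_0^Vh=\Pi^V\tilde h$, where $\tilde h$ is $h$ times a smooth nonvanishing function independent of $V$. The next result localizes the incoming data of a complex spherical wave.

\begin{prp}\label{dense}
Let $0<\tau\in S$, $\psi=\max(0,\tau t)$ and $t_0\in\R$. Every $u\in\E^V(0,\tau)$ is a limit in $e^\psi H_-$ of solutions $\Pi^V_0h$ with $h\in C_c^\infty(\{t>t_0\})$.
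\end{prp}

\pf Suppose that $F\in e^{-\psi}H_+$ annihilates these solutions. Then $v=G_0^VF$ satisfies $bv=0$ for $t>t_0$. By Lemma~\ref{decay} at $p_+$, we have $v\in\D_0\cap\D_{-\tau}$. Since $R_\tau^T=R_{-\tau}$ and $R_0^T=R_0$, Green's formula holds between $v$ and $\D_0+\D_\tau$. So $\lb F,u\rb=\lb v,P_Vu\rb=0$, and the Hahn--Banach theorem applies.\eproof

Next we expand the Green function in complex spherical waves. Take $m_0$ large, and put
$$
\beta_0=0,\quad\beta_j=\tau_{m_0+j}\ \ (j\ge1),\quad\psi_j=\max(\beta_jt,\beta_{j+1}t),\quad\E_j^V=\E^V(\beta_j,\beta_{j+1}).
$$
The operators $D_j=G^V_{\beta_j}-G^V_{\beta_{j+1}}$ take values in $\E_j^V$, and
\begin{equation}\label{dj}
\|e^{-\psi_j}D_jF\|_-\le C\|e^{-\min(\beta_jt,\beta_{j+1}t)}F\|_+ .
\end{equation}
The kernel of $D_j$ is a finite sum $\sum_iu_i(X)v_i(X')$. Here $u_i\in\E_j^V$, and the $v_i$ lie in the range of $D_j^T$, so they are null solutions of $P_V$ in $\D_{-\beta_{j+1}}+\D_{-\beta_j}$. Transposing $bD_j^T$, we obtain
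\begin{equation}\label{pij}
\Pi^V_{\beta_j}h-\Pi^V_{\beta_{j+1}}h=\sum_i\lb bv_i,h\rb u_i\in\E_j^V .
\end{equation}

To estimate these kernels pointwise we need a bound which is almost one power of $\tau$ better than the mean value inequality.

\begin{lma}\label{point}
Let $O'\Subset O\Subset\B$ be open and let $P_Vu=0$ in $O$. For $|\tau|\ge2$,
$$
\sup_{O'}|e^{-\tau t}u|\le C|\tau|^{\frac{n-2}2}(\log|\tau|)^{1/2}\|e^{-\tau t}u\|_{L^2(O)} .
$$
\end{lma}

\pf We may assume that $\tau$ is large and positive and that the norm on the right is $1$. In polar coordinates the half-space is conformal to a part of the cylinder $\R\times\Sp^{n-1}$. A fixed smooth positive multiple $U$ of $u$ solves $(\partial_t^2-\Lambda^2)U=qU$ in $O$. Here $q$ is bounded, and $\Lambda$ acts on spherical harmonics of degree $l$ as $\Lambda_l=l+(n-2)/2$.

Let $v=\chi e^{-\tau t}U$, where $\chi\in C_c^\infty(O)$ is $1$ near $\overline{O'}$. Caccioppoli's inequality gives $\|((\partial_t+\tau)^2-\Lambda^2)v\|_{L^2}\le C\tau$. Since $|(\tau+i\xi)^2-\Lambda_l^2|\ge\tau|\tau-\Lambda_l+i\xi|$, the components of $v$ satisfy
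$$
\sum_l\int\big(1+(\tau-\Lambda_l)^2+\xi^2\big)\|\hat v_l(\xi)\|^2_{L^2(\Sp^{n-1})}\,d\xi\le C .
$$
The part of $v$ with $\Lambda_l>2\tau$ has $L^2$ norm at most $C/\tau$. For a spherical harmonic of degree $l$, the supremum is at most $C(1+l)^{(n-2)/2}$ times the $L^2$ norm. So by the Cauchy--Schwarz inequality the other part is bounded pointwise by $C\tau^{(n-2)/2}(\log\tau)^{1/2}$. We conclude with the elliptic estimate $|v(X)|\le C\tau^{n/2}\|v\|_{L^2(B(X,1/\tau))}$ for $X\in O'$.\eproof

\section{Inverse scattering at one energy}\label{sec4}

We can now state the main result. Convex hulls are taken in $\R^n$. Two subsets of $\partial\B$ can be separated by a hyperplane exactly when they lie in complementary spherical caps, and this property is M\"obius invariant.

\begin{thm}\label{main}
Let $n\ge2$ and $k>0$, and let $\Gamma_\pm\subset\partial\B$ be nonempty open sets. Consider the condition
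\begin{equation}\label{data}
A_{V_1}h=A_{V_2}h\ \text{ on }\Gamma_-\quad\text{for all }h\in C_c^\infty(\Gamma_+).
\end{equation}

\noindent{\rm(i).} If $\conv\Gamma_+\cap\conv\Gamma_-\ne\emptyset$, then any two short range potentials satisfying \eqref{data} are equal almost everywhere.

\noindent{\rm(ii).} If $\conv\overline{\Gamma_+}\cap\conv\overline{\Gamma_-}=\emptyset$, then there are distinct real potentials $V_1,V_2\in(1-|X|^2)^2C^\infty(\overline\B)$ satisfying \eqref{data}.
\end{thm}

The proof of (i) needs two preparations. Assume \eqref{data} and put $W=V_2-V_1$. We write the indices $1,2$ in place of $V_1,V_2$. Fix distinct points $p_\pm\in\Gamma_\pm$, and $t_0>0$ such that the boundary sets $\{\pm t>t_0\}$ lie in $\Gamma_\pm$. Then \eqref{data} implies that, for $h\in C_c^\infty(\{t>t_0\})$,
\begin{equation}\label{data2}
\Pi^2_0h-\Pi^1_0h\in\D,\qquad b(\Pi^2_0h-\Pi^1_0h)=0\quad\text{for }t<-t_0 .
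\end{equation}

\begin{lma}\label{transfer}
Let $\tau\in S$ be large. For each $u\in\E^1(0,\tau)$ there is a unique $Tu\in\E^2(0,\tau)$ with $bTu=bu$ for $t<-t_0$. If $m_0$ is large enough, then $T$ maps $\E_j^1$ to $\E_j^2$, and
\begin{equation}\label{tb}
\|e^{-\psi_j}Tu\|_-\le C\|e^{-\psi_j}u\|_-,\qquad u\in\E_j^1,
\end{equation}
with $C$ independent of $j$.
\end{lma}

\pf Uniqueness follows from Lemma~\ref{decay} and interior unique continuation. In particular $T$ is linear and does not depend on $\tau$.

Let $\psi=\max(0,\tau t)$. For $u\in e^\psi H_-$ put
$$
Lu=-G_0^2(1_{\{t<0\}}Wu)-G^2_\tau(1_{\{t>0\}}Wu),
$$
so that $P_2Lu=-Wu$. Consider the set of $u$ for which there is $e\in\E^2(0,\tau)$ with $bLu=be$ on $\{t<-t_0\}$. It is a closed subspace of $e^\psi H_-$, since $\E^2(0,\tau)$ has finite dimension. It contains $u=\Pi_0^1h$ for $h$ as in \eqref{data2}, with $e=Lu-(\Pi_0^2h-\Pi_0^1h)$. By Proposition~\ref{dense} it contains $\E^1(0,\tau)$. We take $Tu=u+Lu-e$.

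For $j=0$, estimate \eqref{tb} holds by finite dimensionality. Let $j\ge1$, $u\in\E^1_j$ and $w=Tu-u$. Since $P_2w=-Wu$, Lemma~\ref{decay} gives $w\in\D_{\beta_j}+\D_{\beta_{j+1}}$. Decompose $w$ as in \eqref{split}, with $P_0w=-Wu-V_2w$ and $z=e^{\lambda_mt}Y$, where $m=m_0+j$. Put
$$
M=\big(\eta(\beta_j)+\eta(\beta_{j+1})\big)\big(\|e^{-\psi_j}u\|_-+\|e^{-\psi_j}w\|_-\big).
$$
By \eqref{care}, the first two terms of \eqref{split} and their boundary values have norm at most $CM$, with the weight $e^{-\psi_j}$. Now $|e^{\lambda_mt-\psi_j}|=e^{-|t|/2}$, and $bw=0$ on $\{-t_0-1<t<-t_0\}$. Hence $\|bY\|\le CM$. By \eqref{obs}, $\|e^{-\psi_j}z\|_-\le CM$. Thus $\|e^{-\psi_j}w\|_-\le CM$, with $C$ independent of $j$ and $m_0$. For large $m_0$ the term containing $w$ on the right can be absorbed.\eproof

Let $D_j$ be formed with $V_1$, and let $K_j=\sum_iTu_i\otimes v_i$ be the kernel of $TD_j$. We write $t=t(X)$ and $t'=t(X')$.

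\begin{prp}\label{kernel}
The series $K=\sum_{j\ge0}K_j$ converges locally uniformly on $\{t<t'\}$. Its sum solves $P_2K=0$ in $X$ and $P_1K=0$ in $X'$, and has the following properties.

\noindent{\rm(a).} For $X,X'$ in a fixed compact set, $|K(X,X')|\le C(t'-t)^{\frac54-n}$.

\noindent{\rm(b).} For $F\in C_c^\infty(\B)$ we have $KF\sim_{p_-}G^1F$.

\noindent{\rm(c).} For $\ph\in C_c^\infty(\{t<c\})$ we have $K^T\ph\sim_{p_+}G^2\ph$. Moreover, $\chi_+K^T\ph\in\D$ whenever $\chi_+$ is supported in $\{t>c\}$.
\end{prp}

\pf (a). Let $O\Subset\B$ and $j\ge1$. For $F\in L^2(O)$, estimates \eqref{gain} and \eqref{tb} give
$$
\|e^{-\beta_jt}K_jF\|_{L^2(O)}\le C\beta_j^{-1/2}\|e^{-\beta_jt}F\|_{L^2(O)} .
$$
Apply Lemma~\ref{point} in $X$, take the supremum over $F$, and apply the lemma again in $X'$. On compact subsets of $O\times O$ we get
$$
|K_j(X,X')|\le C\beta_j^{\,n-\frac52}(\log\beta_j)\,e^{-\beta_j(t'-t)} .
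$$
Summation proves (a) and the convergence. Each term solves both equations, and so does the sum.

\medskip\noindent(b). We prove a slightly more general fact. Suppose that
\begin{equation}\label{seq}
\|e^{-\beta_j(t-c)}U_j\|_-\le C,\qquad w_j:=U_j-U_{j+1}\in\E_j^1\qquad(j\ge0).
\end{equation}
For $c'<c$, the norms of $U_j$, $w_j$ and $Tw_j$ in $H_-(\{t<c'\})$ are $O(e^{-\beta_j(c-c')})$, by \eqref{tb}. So $U_0=\sum w_j$ in $\{t<c\}$, and $\sum Tw_j$ is a null solution of $P_2$ there. Let $\chi_-$ be supported in $\{t<c\}$. By the equations and Caccioppoli's inequality, $P_0(\chi_-w_j)$ and $P_0(\chi_-Tw_j)$ are summable in $L_+$. Since $b(Tw_j-w_j)=0$ for $t<-t_0$, it follows that
\begin{equation}\label{sum}
\sum_jTw_j\sim_{p_-}U_0 .
\end{equation}
Taking $U_j=G^1_{\beta_j}F$, with $F$ supported in $\{t>c\}$, we obtain (b).

\medskip\noindent(c). The functions $K_j^T\ph$ are null solutions of $P_1$ in $\D_{-\beta_{j+1}}+\D_{-\beta_j}$. By \eqref{dj}, \eqref{tb} and duality, their norms in $H_-(\{t>c'\})$ are $O(e^{-\beta_j(c'-c)})$ for $c'>c$. As in (b), the series $\sum\chi_+K_j^T\ph$ converges in $\D$.

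Let $h\in C_c^\infty(\{t>\max(c,t_0)\})$ be a boundary function. By \eqref{care} and \eqref{pij}, the sequence $U_j=\Pi^1_{\beta_j}h$ satisfies \eqref{seq}. From \eqref{sum}, \eqref{data2} and (UC) we get $\sum Tw_j=\Pi_0^2h$ in $\{t<c\}$. Using \eqref{pij} once more,
$$
\lb bK^T\ph,h\rb=\sum_j\lb\ph,Tw_j\rb=\lb\ph,\Pi_0^2h\rb=\lb bG^2\ph,h\rb .
$$
This proves (c).\eproof

\noindent{\bf Proof of Theorem~\ref{main}(i).} We first join the kernels belonging to different pairs. Call $(p_-,p_+)\in\Gamma_-\times\Gamma_+$ \emph{admissible} for $(X,X')$ if $t(X)<t(X')$. With $\theta(p)=|X-p|/|X'-p|$, this means that $\theta(p_-)<\theta(p_+)$.

Suppose that two admissible pairs have the same $p_-$, and let $K,\tilde K$ be their kernels. For $F$ supported near $X'$, the functions $KF$ and $\tilde KF$ solve $P_2u=0$ in an intersection of two hyperbolic half-spaces. This set is connected, and it contains $X$ and all points near $p_-$. By (b) and (UC), $KF=\tilde KF$ there. Hence $K(X,X')=\tilde K(X,X')$. By (c), the same holds for two admissible pairs with the same $p_+$.

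Now let $(p_-,p_+)$ and $(\tilde p_-,\tilde p_+)$ be any two admissible pairs. At least one of $(p_-,\tilde p_+)$ and $(\tilde p_-,p_+)$ is admissible, for otherwise
$$
\theta(p_-)\ge\theta(\tilde p_+)>\theta(\tilde p_-)\ge\theta(p_+)>\theta(p_-).
$$
Therefore all admissible pairs give the same value $K(X,X')$.

For each nonzero tangent vector $v$ at $X$ there is a pair with $dt(v)>0$. To see this, move $X$ to the origin, where $dt(v)=v\cdot(p_+-p_-)$. If no such pair existed, a hyperplane would weakly separate $\Gamma_+$ from $\Gamma_-$. Being open, these sets would lie in opposite open half-spaces, contrary to the hypothesis. If $dt(v)>0$, then $t>t(X)$ on the whole geodesic ray in the direction $v$, including its endpoint at infinity.

Hence $K(X,X')$ is defined for all $X\ne X'$. By compactness of the unit sphere bundle and (a), we have, locally uniformly near the diagonal,
\begin{equation}\label{sing}
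|K(X,X')|\le C\,{\rm dist}(X,X')^{\frac54-n}.
\end{equation}

The distribution $P_1K(X,\cdot)$ is supported at $X$. Test it on a function which vanishes at $X$ and is cut off at distance $\delta$ from $X$. By \eqref{sing} the result is $O(\delta^{1/4})$, and hence zero. Thus
$$
P_1K(X,\cdot)=a(X)\delta_X
$$
for some function $a$.

Let $P_1u=0$ in a small ball, and let $\chi$ be a cutoff function equal to $1$ on a smaller ball. We have $\chi u\in W^{2,p}$ for all finite $p$, so by \eqref{sing} it can serve as a test function. In the smaller ball,
$$
a(X)u(X)=\int K(X,X')\,[P_1,\chi]u(X')\,dX' ,
$$
and the right side is a null solution of $P_2$. If the ball is small enough, there are solutions $u$ which are $C^1$ close to $1$ and to the $n$ coordinate functions. The first of these shows that $a\in W^{2,p}_{\rm loc}$. All of them satisfy
$$
-2\nabla a\cdot\nabla u+(Wa-\Delta a)u=0\quad\text{almost everywhere},
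$$
and their $1$-jets are linearly independent. It follows that $a$ is constant on $\B$ and $aW=0$.

It remains to exclude $a=0$. Fix $X_0$. Finitely many of the sets $\{t>t(X_0)\}$ cover $\partial\B$. Let $\ph$ be smooth and supported in a sufficiently small ball $O$ around $X_0$, and put $z=K^T\ph$. If $a=0$, then $P_1z=0$ in all of $\B$. By (c) and a partition of unity on $\overline\B$, we have $z\in\D$. Hence $z=0$. By (c) and (UC), $G^2\ph$ then vanishes outside $\overline O$. So $\lb\ph,u\rb=0$ for every solution of $P_2u=0$ near $\overline O$. This cannot hold for all $\ph$. Thus $a\ne0$ and $W=0$.\eproof

\noindent{\bf Proof of Theorem~\ref{main}(ii).} The closures of $\Gamma_\pm$ lie in complementary open caps. Choose half-space coordinates in which these caps are $\{|x|>1\}\cup\{\infty\}$ and $\{|x|<1\}$. Then, for some $\delta>0$, we have $\Gamma_-\subset\{t<-\delta\}$ and $\Gamma_+\subset\{t>2\delta\}$. Let $0\le\gamma\in C_c^\infty(-\delta,\delta)$ be nonzero, and put $V=\gamma(t)/\cosh^2r$. This potential lies in $(1-|X|^2)^2C^\infty(\overline\B)$.

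Let $\phi_m$ solve $\phi''=(\lambda_m^2+\gamma)\phi$, with $\phi_m=e^{\lambda_mt}$ for $t<-\delta$. For $t>\delta$ write $\phi_m=a_me^{\lambda_mt}+a_m'e^{-\lambda_mt}$. Then $a_m\ne0$, since $-\lambda_m^2$ is not an eigenvalue of the nonnegative operator $-\partial_t^2+\gamma$. The Volterra equation gives $a_m\to1$ and $|\phi_m|\le Ce^{\tau_m\delta}$ on $[-\delta,\delta]$.

Let $h\in C_c^\infty(\{2\delta<t<\infty\})$. For the zero potential, the decomposition \eqref{pij} is available with all the exponents $\tau_m$, $m\ge0$. Together with \eqref{care} it gives
$$
\Pi^0_0h=\sum_{m\ge0}e^{\lambda_mt}Y_m\quad\text{for }t<2\delta,
$$
where $Y_m\in\Y_m$ has size $O(e^{-2\delta\tau_m})$ in the norm on the left of \eqref{obs}. The functions $w_m=(a_m^{-1}\phi_m-e^{\lambda_mt})Y_m$ belong to $\D_0$ and satisfy
$$
P_0w_m=-Va_m^{-1}\phi_mY_m,\qquad P_Vw_m=-Ve^{\lambda_mt}Y_m .
$$
So $\sum w_m$ converges in $\D_0$, and its sum is $\Pi_0^Vh-\Pi_0^0h$. For $t<-\delta$ this sum depends on $\gamma$ only through the numbers $a_m$. These do not change when $\gamma$ is translated. Hence $\gamma$ and a small translate of $\gamma$ give two potentials satisfying \eqref{data} for our $h$. The general case follows by density in $L^2$.\eproof

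\section{Disjoint data in a Euclidean ball}\label{sec5}

We now give $\B$ the Euclidean metric. Let $q\in L^\infty(\B)$, and assume that $0$ is not a Dirichlet eigenvalue of $-\Delta+q$. Let $\Lambda_q$ be the Dirichlet-to-Neumann map.

\begin{thm}\label{ball}
Let $n\ge2$ and let $\Gamma_\pm\subset\partial\B$ be nonempty open sets. If $\conv\Gamma_+\cap\conv\Gamma_-\ne\emptyset$, then the map
$$
C_c^\infty(\Gamma_+)\ni h\mapsto\Lambda_qh|_{\Gamma_-}
$$
determines $q$. If $\conv\overline{\Gamma_+}\cap\conv\overline{\Gamma_-}=\emptyset$, then two distinct nonnegative potentials in $C^\infty(\overline\B)$ give the same map.
\end{thm}

\pf For a pair $p_\pm$, the ball is conformal to the half-cylinder $Z=\R\times\Sp^{n-1}_+$, with axial variable $t$. The equation becomes
$$
(-\partial_t^2+\Lambda^2+V)u=0,\qquad|V|\le Ce^{-2|t|},
$$
where $\Lambda^2=-\Delta_{\Sp^{n-1}}+(n-2)^2/4$. Its Dirichlet eigenvalues on the hemisphere are $\lambda_m^2$, with $\lambda_m=m+n/2$. Let $\Y_m$ be the eigenspaces and $\tau_m=\lambda_m-\frac12$. We make the replacements
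$$
H_\pm=L^2(Z),\qquad\D_\tau=e^{\tau t}(H^2\cap H^1_0)(Z),\qquad\D=(H^2\cap H_0^1)(\B),
$$
and let $b$ be the inward normal derivative. Then $\Pi_0^V$ solves the Dirichlet problem, and equality of the data gives \eqref{data2}. The space $H_0^1$ is conformally invariant, so $P_V$ is invertible on $\D_0$ by the assumption on $q$. The relation $\sim_p$ means equality of Cauchy data near $p$.

By the spectral theorem, $\|e^{-\tau t}R_\tau e^{\tau t}\|\le C/(1+|\tau|)$ on $L^2(Z)$ for $\tau\in S$. This is the Carleman estimate of \cite[Lemma~2.1]{sw} for functions odd in $y$. It gives the interior part of \eqref{care}, and it gives \eqref{gain} for sources in a fixed compact set, which is the only case used. The description of the kernel in Proposition~\ref{carleman} is unchanged. The map $b$ is injective on $\Y_m$, which is all that Lemma~\ref{decay} needs from \eqref{obs}.

For the boundary term in \eqref{care}, the $H^2$ estimate gives only the bound $C(1+|\tau|)$. Uniform boundary estimates were used for two purposes. The first was to bound $\Pi_\tau^Vh$. There a polynomial factor is absorbed, because the support of $h$ is a compact subset of the open set $\{t>c\}$.

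The second was the proof of \eqref{tb} for $j\ge1$, which is now simpler. If $u\in\E_j^1$, the decay of $W$ gives
$$
\|e^{-\beta_{j+1}t}Wu\|_{L^2}\le C\|e^{-\psi_j}u\|_{L^2}.
$$
By Lemma~\ref{decay}, $Tu-u\in\D_{\beta_{j+1}}$. Hence $Tu-u=-G^2_{\beta_{j+1}}Wu$, and \eqref{tb} follows.

With these changes, Sections~3 and~4 prove the uniqueness statement. For the counterexample we take $V=\gamma(t)$ on $Z$ in the proof of Theorem~\ref{main}(ii).\eproof

\begin{rem}
The convex hulls of two disjoint sets meet, for instance, when $\Gamma_+$ contains both ends of one diameter and $\Gamma_-$ contains both ends of another. So four arbitrarily small patches suffice in every dimension, while two spherical caps with disjoint closures never suffice. Theorems~\ref{main} and~\ref{ball} leave open the borderline case in which the convex hulls are disjoint but their closures touch.
\end{rem}

\end{document}
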